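\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\veps}{\varepsilon}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}

\title{Good Locally Testable Codes with Small Query Size\\ and Nearly Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First and Lazarovici showed that good $q$-query locally testable codes (LTCs) on a $d$-letter alphabet exist for all $q,d\geq 2$ except $q=d=2$. We study how high the rate of such codes can be. In every admissible case the best rate is at least $\frac1{60}$, and its gap to $1$ is $\frac{1}{q\log d}$ up to a factor of $O(\log\log 4d)$. For linear codes with linear testers, the gap is $\Theta(\frac1q)$.

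We also determine the exact trade-off between rate and distance on large constant alphabets, for every $q\geq 2$. At relative distance $\delta$, the best rate of a linear $q$-query LTC tends to $1-\frac{\delta}{1-(1-\delta)^q}$, whereas non-linear LTCs approach the Singleton bound $1-\delta$ with only \emph{two} queries. The main tools are ways of verifying long linear equations by two-letter constraints with almost no auxiliary information.
\end{abstract}

\section{Introduction}

In what follows, $\Sigma$ denotes a finite alphabet, $\F$ a finite field, and $\log$ the binary logarithm. Codes come in families whose block length tends to infinity while the alphabet stays fixed. Section~\ref{sec:prelim} contains the remaining conventions.

A code $C\subseteq\Sigma^n$ is a \emph{$q$-query locally testable code} (LTC) if some randomized test reading at most $q$ letters never rejects a codeword, and rejects any other word with probability at least a constant times its relative distance from $C$. It is \emph{good} if its rate and relative distance are bounded away from $0$. It is an \emph{$\F$-LTC} if $\Sigma$ is an $\F$-vector space and the test checks $\F$-linear conditions.

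Good LTCs were first constructed by Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}. The codes of \cite{DELLM} can have any rate $r<1$, with a number of queries polynomial in $\frac1{1-r}$. First and Kaufman \cite{FK} brought the number of queries down to $2$ on a large alphabet. First and Lazarovici \cite[Thm.~1.1]{FL} then proved that good $q$-query LTCs on $\Sigma$ exist whenever $(q,|\Sigma|)\neq(2,2)$, and good $q$-query $\F$-LTCs exist whenever $(q,\dim\Sigma)\neq(2,1)$. The two exceptions had been shown to be impossible by Ben-Sasson, Goldreich and Sudan \cite{BGS}.

The rates obtained in this way are very small. The alphabet reductions of \cite{FL} start from a code of \cite{FK}, whose rate cannot exceed $\frac12$, and multiply the rate by at most $\frac{\log|\Sigma_0|}{|\Sigma_0|}$, where $\Sigma_0$ is the large alphabet of that code. This leaves open how much rate one must really give up in order to test with $q$ queries.

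\subsection*{Main Results}

For $q,d\geq 2$ and $0<\delta<1$, let $R(q,d,\delta)$ be the supremum of the rates of $q$-query LTCs with $d$ letters and relative distance $\delta$. Put $R(q,d)=\sup_{\delta>0}R(q,d,\delta)$. Define $R_\F(q,k,\delta)$ and $R_\F(q,k)$ in the same way, using $\F$-LTCs with alphabet $\F^k$. The main theorem of \cite{FL} says that $R(q,d)$ and $R_\F(q,k)$ are positive outside the two exceptional cases. We strengthen this as follows.

\begin{thm}\label{TH:rate}
There is an absolute constant $c$ such that the following hold for all $q\geq 2$.
\begin{enumerate}[label=(\roman*)]
\item If $d\geq 2$ and $(q,d)\neq(2,2)$, then
\[
\max\left\{\frac1{60},\ 1-\frac{c\log\log 4d}{q\log d}\right\}\leq R(q,d)\leq 1-\frac{1}{2q\log d}.
\]
\item If $k\geq 1$ and $(q,k)\neq(2,1)$, then for every finite field $\F$,
\[
\max\left\{\frac1{39},\ \frac{q-2}{q+10}\right\}\leq R_\F(q,k)\leq 1-\frac1q .
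\]
\end{enumerate}
\end{thm}

Thus there are good $2$-query LTCs of rate arbitrarily close to $1$, although no linear ones have rate above $\frac12$. On large alphabets, we obtain exact answers for every value of the distance.

\begin{thm}\label{TH:tradeoff}
Let $q\geq2$ and $0<\delta<1$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\lim_{d\to\infty}R(q,d,\delta)=1-\delta$.
\item $\displaystyle\lim_{k\to\infty}R_\F(q,k,\delta)=1-\frac{\delta}{1-(1-\delta)^q}$ for every finite field $\F$.
\end{enumerate}
\end{thm}

By (i), whenever $r+\delta<1$, every sufficiently large alphabet carries a $2$-query LTC of rate $r$ and relative distance $\delta$. By (ii), the corresponding threshold for $2$-query $\F$-LTCs is $r=\frac{1-\delta}{2-\delta}$.

\begin{remark}
The new content of both theorems lies in the lower bounds; the upper bounds follow from known arguments. As in \cite{FL}, the soundness of our codes is a constant depending on the other parameters, and we do not optimize it. The same applies to the relative distance in Theorem~\ref{TH:rate}.
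\end{remark}

\subsection*{Proof Idea}

We start from a good LTC over an arbitrary abelian group $Z$, defined by equations $x_1+\dots+x_K=0$. Here $K$ is as large as we like, and each letter occurs in only twelve equations. We then replace every equation by a \emph{gadget}: a system of $q$-letter constraints involving some auxiliary information. This information must be short, to keep the rate, and uniquely determined, to keep the distance. Storing partial sums already gives Theorem~\ref{TH:rate}(ii) and the bound $\frac1{60}$.

Partial sums are as long as the letters themselves, so they cannot give a rate near $1$ with two queries. To do better, take $K=|Z|$. If $x_1,\dots,x_K$ are pairwise distinct, which is a condition on pairs, then their sum is known. More generally, suppose that each $x_i$ occupies a slot, that no slot is used twice, and that all used slots belong to a stored list of exactly $K$ slots. Then the list is the set of used slots, and the sum can be read from it. We assign the slots by a greedy hashing procedure. It succeeds on \emph{every} input, costs $O(\log\log|Z|)$ bits per letter, and its execution can be certified by two-letter constraints.

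For Theorem~\ref{TH:tradeoff}, we show that a single code of suitable constant length, defined by $q$-letter constraints, can be turned into a $q$-query LTC with almost the same rate and distance. The point is to arrange the symbols so that all the checks added for the sake of testability fall inside single letters. A generic sparse linear code then gives (ii). For (i) we use a Reed--Solomon code. Its equations can be checked by pairs because the squared length of an integer combination of vectors is determined by their pairwise inner products.

\begin{problem}
Can the factor $\log\log4d$ be removed from Theorem~\ref{TH:rate}(i)? What is the exact value of $R_{\F_2}(3,1)$?
\end{problem}

\subsection*{Relation to Other Works on the Rate of LTCs}

Our starting code is that of \cite{DELLM}, with the local codes analyzed by Dinur, Sudan and Wigderson \cite{DSW}. In particular, a rate of $1-O(\frac1q)$ for binary codes and large $q$ is implicit in those works. We include a proof because we need the code over all abelian groups, together with some of its structure. Splitting a parity check by partial sums is standard; see \cite[Thm.~A.1]{BSV}, and see \cite{WY} for a recent use of good LTCs with three-bit checks. Our ternary gadget adapts \cite[Lem.~5.8]{FL}. The termination argument for the greedy procedure is the online matching argument of Musatov, Romashchenko and Shen \cite{MRS}.

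Kopparty, Meir, Ron-Zewi and Saraf \cite{KMRS} used the distance amplification of Alon, Edmonds and Luby \cite{AEL} to build LTCs approaching the Singleton bound. Applied to \cite{DELLM}, their method gives a constant number of queries, but that constant grows as the bound is approached. We use the same amplification while keeping $q$ fixed. Our multi-dimensional arrangement of symbols resembles that of array codes for distributed storage \cite{YB}. The inner product trick goes back to Behrend \cite{Beh}. It was used to reduce $k$-SUM to $k$-Clique by Abboud, Lewi and Williams \cite{ALW}, and Lemma~\ref{LM:squares} below is essentially an integer version of a theorem of Gowers and Janzer \cite{GJ}.

Finally, the upper bound on $R(q,d)$ is the coding argument of Paturi, Pudl\'ak and Zane \cite{PPZ}. The upper bound on $R_\F(q,k,\delta)$ is the usual erasure count for low-density parity-check codes, cf.\ \cite{Sho}.

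\subsection*{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:base} presents the starting code. Gadgets are introduced in Section~\ref{sec:gadgets}, and the hashing gadget is built in Section~\ref{sec:hash}. Section~\ref{sec:short} turns short codes into LTCs. Section~\ref{sec:final} proves the upper bounds and deduces Theorems~\ref{TH:rate} and~\ref{TH:tradeoff}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Codes and Testers}

We write $[n]=\{1,\dots,n\}$, and $\dist$ denotes the \emph{unnormalized} Hamming distance. The rate of $C\subseteq\Sigma^n$ is $r(C)=\frac1n\log_{|\Sigma|}|C|$. We say that $C$ has rate $r$ if $r(C)\geq r$, and relative distance $\delta$ if distinct codewords differ in at least $\delta n$ letters. An \emph{$\F$-code} is a subspace of $\Sigma^n$, where $\Sigma$ is an $\F$-vector space.

A \emph{$q$-letter constraint} is a condition on words that depends on at most $q$ fixed positions. It is \emph{linear} if the words satisfying it form a subspace. A code is \emph{defined by} a list of constraints if it is the set of words satisfying all of them. A $q$-query tester checks a random $q$-letter constraint that holds on $C$. It has soundness $\mu$ if it rejects each $w\in\Sigma^n$ with probability at least $\mu\dist(w,C)/n$. An LTC is required to have a fixed soundness $\mu>0$ along the family. In particular, each code of a $q$-query LTC is defined by $q$-letter constraints.

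A \emph{$q$-letter testing system} for a family of codes consists, for each member $C\subseteq\Sigma^n$, of a list of $O(n)$ $q$-letter constraints defining $C$, such that a word violating $\nu$ of them is at distance $O(\nu)$ from $C$. The implied constants must not depend on $n$. By checking a uniformly random constraint, we see that such a family is a $q$-query LTC, and an $\F$-LTC if the constraints are linear.

\begin{lem}\label{LM:enlarge}
Suppose that a family of codes on some alphabet $\Sigma_0$ has rate $r$, relative distance $\delta$ and a $q$-letter testing system. Then $\liminf_{d\to\infty}R(q,d,\delta)\geq r$. If the constraints are $\F$-linear, then also $\liminf_{k\to\infty}R_\F(q,k,\delta)\geq r$.
\end{lem}

\begin{proof}
Given $\Sigma$, let $t$ be maximal with $|\Sigma_0|^t\leq|\Sigma|$. Embed $\Sigma_0^t$ in $\Sigma$ and fix a retraction $\Sigma\to\Sigma_0^t$, both linear in the linear case. Interleaving $t$ codewords gives a code on $\Sigma$ with relative distance $\delta$ and rate $\frac{t}{t+1}r$. Require each letter to lie in $\Sigma_0^t$, and impose the original constraints on each of the $t$ components of the retracted word. This is a testing system.
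\end{proof}

\subsection{Expanders}

Lubotzky, Phillips and Sarnak \cite{LPS} constructed an infinite family $\calG$ of finite groups with connected $6$-regular Cayley graphs, all of whose eigenvalues other than $6$ have absolute value at most $2\sqrt5$. Taking all products of a fixed number of generators, and repeating the resulting list, gives the following. It is the only external result used in our constructions.

\begin{lem}\label{LM:expanders}
For every $\lambda>0$ there is an integer $D(\lambda)$ with the following property. If $m$ is a multiple of $D(\lambda)$ and $G\in\calG$, then there is an inversion-invariant multiset $g_1,\dots,g_m\in G$ such that the operators
\[
f\mapsto\Big(y\mapsto\tfrac1m\textstyle\sum_i f(g_iy)\Big)\qquad\text{and}\qquad f\mapsto\Big(y\mapsto\tfrac1m\textstyle\sum_i f(yg_i)\Big)
\]
have norm at most $\lambda$ on the real functions on $G$ with sum $0$.
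\end{lem}

\section{An LTC with Twelve Checks per Letter}\label{sec:base}

In this section we describe the code from which all our codes are derived. Given some partitions of a finite set $X$ and a finite abelian group $Z\neq0$, their \emph{sum code} is the group of words in $Z^X$ whose sum over every block is $0$. Blocks of different partitions are counted separately. If there are $w$ partitions and all blocks have size $K$, the sum code has rate $1-\frac wK$.

\begin{thm}[after \cite{DELLM,DSW}]\label{TH:base}
For every $K\geq2$ there are a finite set $\Omega$, six partitions of $\Omega$ into blocks of size $K$, and $\eta>0$, with the following property. Every $G\in\calG$ has permutations $(\pi_\omega)_{\omega\in\Omega}$ such that the sets
\begin{equation}\label{EQ:blocks}
\{(y,\omega):\omega\in\beta\},\qquad \{(\pi_\omega^{-1}(v),\omega):\omega\in\beta\}\qquad(y,v\in G,\ \beta\text{ a block of }\Omega)
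\end{equation}
form twelve partitions of $X:=G\times\Omega$ whose sum code $B(Z)$ satisfies, for every $Z$:
\begin{enumerate}[label=(\roman*)]
\item every nonzero word of $B(Z)$ has weight at least $\eta|X|$;
\item every $x\in Z^X$ with $\nu$ nonzero block sums has $\dist(x,B(Z))\leq\nu/\eta$.
\end{enumerate}
\end{thm}

We denote the sum code of the six partitions of $\Omega$ by $T(Z)$. It will be a tensor square, and we begin with its factor.

\subsection{The Local Code}

\begin{lem}\label{LM:unique}
For every $K$ there is $\alpha\in(0,\frac12]$ such that, for every multiple $\Delta$ of $K$, there are three partitions of $[\Delta]$ into blocks of size $K$ with the following property: every $S\subseteq[\Delta]$ with $|S|\leq\alpha\Delta$ meets at least $|S|/2$ blocks in exactly one point.
\end{lem}

\begin{proof}
Take $\alpha\leq\frac1{2K}$ and choose the partitions independently and uniformly. Fix $S$ of size $s\leq\alpha\Delta$. In each partition, reveal the blocks of the elements of $S$ one by one. Each of these $3s$ steps hits a block already hit with conditional probability at most $2sK/\Delta$. If there are fewer than $5s/4$ such repeats, then at least $3s-2\cdot\frac{5s}4=\frac s2$ blocks are hit exactly once. So the probability that some $S$ of size $s$ fails is at most
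\[
\Big(\frac{e\Delta}{s}\Big)^s2^{3s}\Big(\frac{2sK}{\Delta}\Big)^{5s/4}\leq\big(8e(2K)^{5/4}\alpha^{1/4}\big)^s .
\]
For small $\alpha$ this is at most $3^{-s}$, and $\sum_{s\geq1}3^{-s}<1$.
\end{proof}

Let $C_0\subseteq Z^\Delta$ be the sum code of these partitions. Its nonzero words have weight greater than $\alpha\Delta$. Put $\Omega=[\Delta]^2$, and let $T=T(Z)$ consist of the arrays whose rows and columns all lie in $C_0$. This is the sum code of six partitions of $\Omega$. Put $\kappa=\alpha^2/24$.

\begin{lem}\label{LM:agree}
Let $U,V\in Z^\Omega$ differ in $t$ entries. Suppose that the rows of $U$ and the columns of $V$ lie in $C_0$. Then there is $W\in T$ such that the number of rows in which $W$ differs from $U$, plus the number of columns in which it differs from $V$, is at most $\frac{t}{\kappa\Delta}$.
\end{lem}

\begin{proof}
If $t\geq2\kappa\Delta^2$, take $W=0$. Assume otherwise, and put $E=U-V$. For a block $\beta\subseteq[\Delta]$, the sum of the rows of $E$ indexed by $\beta$ equals the corresponding sum for $U$, so it lies in $C_0$. Call $\beta$ \emph{bad} if this sum is nonzero. The weights of these sums add up to at most $3t$, so at most $\frac{3t}{\alpha\Delta}$ blocks are bad.

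Let $J$ be the set of columns of $E$ of weight greater than $\alpha\Delta/2$, so that $|J|\leq\frac{2t}{\alpha\Delta}\leq\alpha\Delta$. Let $I$ be the union of the supports of the other columns. The support $S$ of a column has the property that every block meeting $S$ in exactly one point is bad, and this property passes to unions. By Lemma~\ref{LM:unique}, a set with this property and with size at most $\alpha\Delta$ has size at most $\frac{6t}{\alpha\Delta}\leq\alpha\Delta/2$. Adding the supports one at a time therefore gives $|I|\leq\frac{6t}{\alpha\Delta}\leq\alpha\Delta/2$. The arrays $U$ and $V$ agree outside the rows $I$ and the columns $J$.

Every nonempty subset of $J$ meets some block in exactly one point. By induction, there are integers $m_{jj'}$ such that $c_j=\sum_{j'\notin J}m_{jj'}c_{j'}$ for all $c\in C_0$ and $j\in J$. Let $W$ agree with $V$ in the columns outside $J$, and define its other columns by these formulas. Then all columns of $W$ lie in $C_0$, and $W$ agrees with $U$ in every row outside $I$. The sum of the columns of $W$ indexed by a block is thus a word of $C_0$ supported on $I$, so it is $0$. Hence $W\in T$, and $|I|+|J|\leq\frac{8t}{\alpha\Delta}\leq\frac t{\kappa\Delta}$.
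\end{proof}

\subsection{The Global Code}

\begin{proof}[Proof of Theorem~\ref{TH:base}]
Let $\Delta$ be a multiple of $K$ and of $D(\kappa/4)$. Take $g_1,\dots,g_\Delta\in G$ as in Lemma~\ref{LM:expanders} with $\lambda=\kappa/4$, and put $\pi_{(i,j)}(y)=g_iyg_j$.

Our \emph{vertices} are the elements of $G\times\{00,10,01,11\}$; the second component is the \emph{type}. We regard $(y,(i,j))\in X$ as a square with label $(i,j)$ and corners
\[
(y,00),\quad(g_iy,10),\quad(yg_j,01),\quad(g_iyg_j,11).
\]
A vertex $u$ is a corner of exactly one square with each label, so a word $x\in Z^X$ has a \emph{view} in $Z^\Omega$ at $u$. Row $i$ at $u$ consists of the same squares as row $i$ at a vertex $u^i$, whose type differs in the first bit. Likewise, column $j$ is shared with a vertex $u_j$, whose type differs in the second bit. We call the shared rows and columns \emph{edges}. The square $(i,j)$ at $u$ has corners $u$, $u^i$, $u_j$ and $(u^i)_j=(u_j)^i$.

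By \eqref{EQ:blocks}, $x\in B(Z)$ if and only if its views at the vertices of types $00$ and $11$ lie in $T$. Every edge has an endpoint of one of these types, so this holds if and only if all views lie in $T$.

For a real function $f$ on the vertices, put $(Mf)(u)=\frac1{2\Delta}\big(\sum_if(u^i)+\sum_jf(u_j)\big)$. We claim that
\begin{equation}\label{EQ:spread}
f\geq0,\quad f\neq0,\quad Mf\geq\tfrac\kappa2f\qquad\Longrightarrow\qquad|\operatorname{supp}f|\geq\tfrac\kappa4|G|.
\end{equation}
Indeed, let $P$ be the orthogonal projection onto the functions that are constant on each type. The operator $M$ commutes with $P$, has norm at most $1$, and has norm at most $\kappa/4$ on $\ker P$. By the Cauchy--Schwarz inequality,
\[
\tfrac\kappa2\|f\|^2\leq\langle f,Mf\rangle\leq\tfrac\kappa4\|f\|^2+\|Pf\|^2\leq\Big(\tfrac\kappa4+\tfrac{|\operatorname{supp}f|}{|G|}\Big)\|f\|^2 .
\]
We now prove the theorem with $\eta=\frac{\kappa}{32\Delta^3}$.

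(i) Let $f$ be the indicator of the vertices at which a given nonzero codeword has a nonzero view. A nonzero element of $T$ has more than $\alpha\Delta$ nonzero rows and more than $\alpha\Delta$ nonzero columns, so $Mf\geq\alpha f$. By \eqref{EQ:spread}, the codeword has weight at least $\kappa|G|/16\geq\eta|X|$.

(ii) Let $W_u$ be the view of $x$ at $u$ if that view lies in $T$, and $0$ otherwise. Each block lies in one edge, so the second case occurs for at most $2\nu$ vertices. Call an edge \emph{disputed} if the arrays at its two endpoints differ on it. At most $4\Delta\nu$ edges are disputed. As long as possible, replace a single $W_u$ by another element of $T$ so as to reduce the number of disputed edges. This stops after at most $4\Delta\nu$ steps. Let $f(u)$ be the final number of disputed edges at $u$.

Fix $u$. Let $U$ be the array whose $i$-th row is that of $W_{u^i}$, and $V$ the array whose $j$-th column is that of $W_{u_j}$. If $U$ and $V$ differ at $(i,j)$, then one of them differs there from the array at the fourth corner. So column $j$ at $u^i$ or row $i$ at $u_j$ is disputed. Hence $U$ and $V$ differ in at most $2\Delta(Mf)(u)$ entries. Since $W_u$ cannot be improved, Lemma~\ref{LM:agree} gives $f(u)\leq\frac2\kappa(Mf)(u)$.

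If $f\neq0$, then \eqref{EQ:spread} gives $4\Delta\nu\geq\kappa|G|/8$, so $\nu/\eta\geq|X|$ and there is nothing to prove. If $f=0$, the arrays $W_u$ are the views of a codeword. This codeword differs from $x$ in at most $\Delta^2(2+4\Delta)\nu\leq\nu/\eta$ squares.
\end{proof}

\section{Gadgets for Long Sums}\label{sec:gadgets}

We next explain how to replace the equations of Theorem~\ref{TH:base} by constraints on few letters.

\begin{dfn}
Let $Z\neq0$ be a finite abelian group, $A$ a finite set of \emph{tags}, and $\Sigma$ an alphabet. A \emph{$q$-query gadget of length $K$ and cost $m$} is a list of constraints on $K$ main variables $(x_i,a_i)\in Z\times A$ and $m$ auxiliary variables in $\Sigma$, such that:
\begin{enumerate}[label=(\arabic*)]
\item each constraint involves at most $q$ variables;
\item projection to $(x_1,\dots,x_K)$ is a bijection from the set of solutions onto $\{x\in Z^K:\sum_ix_i=0\}$.
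\end{enumerate}
The gadget is \emph{untagged} if $|A|=1$. It is \emph{linear} if, in addition, $Z$ is a subspace of an $\F$-vector space $\Sigma$ and the constraints are linear.
\end{dfn}

\begin{thm}\label{TH:gadget}
Given such a gadget with $K>12$ and $|Z||A|^{12}\leq|\Sigma|$, there is a good $q$-query LTC with alphabet $\Sigma$ and rate
\[
\frac{1-12/K}{1+12m/K}\cdot\frac{\log|Z|}{\log|\Sigma|}.
\]
If the gadget is linear, the code is an $\F$-LTC.
\end{thm}

\begin{proof}
Embed $Z\times A^{12}$ in $\Sigma$ and fix a retraction onto it, linear in the linear case. Take $X$ and $B(Z)$ from Theorem~\ref{TH:base}. Our words have a main letter for each element of $X$, and $m$ auxiliary letters for each of the $12|X|/K$ blocks. We require every main letter to lie in $Z\times A^{12}$. For each block of the $j$-th partition, we impose the gadget on its auxiliary letters and its retracted main letters, using their $j$-th tags.

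Each $x\in B(Z)$ extends to a unique solution $\widehat x$, and there are no other solutions. This gives the stated rate, and a relative distance of $\eta/(1+12m/K)$.

Suppose that $w$ violates $\nu$ constraints. Retracting changes at most $\nu$ letters, so assume that all main letters lie in $Z\times A^{12}$, and let $x\in Z^X$ consist of their $Z$-components. The gadget fails on at most $\nu$ blocks, so there is $x'\in B(Z)$ with $\dist(x,x')\leq\nu/\eta$. Consider a block on which the gadget holds and $x=x'$. By uniqueness, $w$ and $\widehat{x'}$ have the same tags and auxiliary letters for that block. There are at most $\nu+12\nu/\eta$ other blocks, so $\dist(w,\widehat{x'})=O(\nu)$. Our constraints therefore form a testing system.
\end{proof}

\begin{prp}\label{PR:simple}
For every finite field $\F$:
\begin{enumerate}[label=(\roman*)]
\item if $q\geq3$, $d\geq2$ and $k\geq1$, then $R(q,d)$ and $R_\F(q,k)$ are at least $\frac{q-2}{q+10}$;
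\item if $d\geq4$ and $k\geq2$, then $R(2,d)$ and $R_\F(2,k)$ are at least $\frac1{39}$;
\item $R(2,3)\geq\frac1{37}\log_32>\frac1{60}$.
\end{enumerate}
\end{prp}

\begin{proof}
We give untagged gadgets, apply Theorem~\ref{TH:gadget}, and let $K\to\infty$. Write $u_t=x_1+\dots+x_t$. In each case we impose $u_0=u_K=0$.

(i) Take $Z=\Sigma=\Z/d\Z$ or $Z=\Sigma=\F^k$, and let $q-2$ divide $K$. Store $u_t$ for every positive multiple $t$ of $q-2$. The relation between consecutive stored sums involves $q$ variables, and the cost is $K/(q-2)$.

(ii) Take $Z=\Z/\lfloor\sqrt d\rfloor\Z$ or $Z=\F^{\lfloor k/2\rfloor}$. Then $Z^2$ embeds in $\Sigma$ and $|Z|^3\geq|\Sigma|$. The $t$-th auxiliary variable is required to lie in $Z^2$, and it stores $(u_{t-1},x_t)$. Compare it with the $t$-th main variable and with the next auxiliary variable. The cost is $K$, so the rate tends to at least $\frac1{13}\cdot\frac13$.

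(iii) Take $Z=\F_2$ and $\Sigma=\{0,1,*\}$. Store the bits $u_1,\dots,u_K$ and letters $z_{t,b}$ for $t\in[K]$ and $b\in\F_2$. Impose three $2$-letter constraints for each $(t,b)$: that $z_{t,b}\neq*$ if and only if $u_{t-1}=b$; that $z_{t,b}\in\{*,x_t\}$; and that $z_{t,b}\in\{*,u_t+b\}$. They force $u_t=u_{t-1}+x_t$ and determine all $z_{t,b}$. The cost is $3K$.
\end{proof}

\section{Verifying a Sum by Hashing}\label{sec:hash}

This section constructs the gadget behind the main estimate of Theorem~\ref{TH:rate}(i). Here the $O$-notation hides only absolute constants.

\begin{thm}\label{TH:hash}
There is $d_0$ such that for all $d\geq d_0$ and $q\geq2$,
\[
R(q,d)\geq1-O\Big(\frac{\log\log d}{q\log d}\Big).
\]
\end{thm}

Throughout the section, $|\Sigma|=d$ is large, $b=\lceil\log d\rceil$, and $Z=\Z/p\Z$ for an integer $p$ with $\sqrt d\leq p\leq d$. We first place $p$ elements of $Z$ in slots, then certify the placement, and finally store the certificate.

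\subsection{Greedy Placement}

\begin{lem}\label{LM:offsets}
There are offsets $o(i,s)\in Z$, for $i\in[p]$ and $s\in[4b]$, such that for every nonempty $I\subseteq[p]$ and every $x\in Z^I$,
\[
\big|\{x_i+o(i,s):i\in I,\ s\in[4b]\}\big|>|I|/2 .
\]
\end{lem}

\begin{proof}
Choose the offsets independently and uniformly. There are at most $p^{3t}$ choices of a set $I$ of size $t$, a word $x\in Z^I$ and a set $Y\subseteq Z$ of size $\lfloor t/2\rfloor$. For each, the probability that all the sums lie in $Y$ is at most $2^{-4bt}\leq p^{-4t}$. Finally, $\sum_{t=1}^pp^{-t}<1$.
\end{proof}

A \emph{slot} is a pair $(z,\ell)\in Z\times[2b]$, and $\ell$ is its \emph{level}. Let $A=[2b]\times[4b]$, ordered lexicographically. Given $x\in Z^p$, an index $i$ and $a=(\ell,s)\in A$, define the slot
\[
\sigma_i(a)=(x_i+o(i,s),\ell).
\]
It depends on $x$ only through $x_i$. The \emph{greedy procedure} goes over $i=1,\dots,p$ in order. It assigns to $i$ the least $a_i\in A$ for which $\sigma_i(a_i)$ is not yet taken, and takes that slot. If there is no such $a_i$, it skips $i$.

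\begin{lem}\label{LM:greedy}
For every $x\in Z^p$, no index is skipped. Moreover, there are integers $0\leq c_z\leq2b$ such that the slots taken are exactly the $(z,\ell)$ with $\ell\leq c_z$.
\end{lem}

\begin{proof}
Let $I_\ell$ be the set of indices that do not receive a slot of level at most $\ell$, so that $I_0=[p]$. For $\ell\geq1$, all slots $\sigma_i(\ell,s)$ with $i\in I_\ell$ are taken, necessarily by members of $I_{\ell-1}\setminus I_\ell$. Lemma~\ref{LM:offsets} gives $|I_{\ell-1}|-|I_\ell|\geq|I_\ell|/2$. Hence $|I_{2b}|\leq(\frac23)^{2b}\,2^b<1$. For the second claim, if $i$ takes $\sigma_i(\ell,s)$ with $\ell>1$, then $\sigma_i(\ell-1,s)$ was already taken.
\end{proof}

\subsection{Certifying the Placement}

Now regard $a_i=(\ell_i,s_i)\in A$ and $c_z\in\{0,\dots,2b\}$ as unknowns. Call a slot $(z,\ell)$ \emph{marked} if $\ell\leq c_z$, and consider the following conditions.
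\begin{enumerate}[label=(C\arabic*)]
\item $\sigma_j(a_j)\neq\sigma_i(a)$ whenever $i<j$ and $a\leq a_i$, and whenever $i=j$ and $a<a_i$.
\item $\sigma_i(a)$ is marked whenever $a\leq a_i$.
\item $\sum_zc_z=p$.
\item $\sum_zc_z\cdot z-\sum_io(i,s_i)=0$ in $Z$.
\end{enumerate}

\begin{lem}\label{LM:certify}
For every $x\in Z^p$, conditions (C1)--(C3) have exactly one solution. It satisfies (C4) if and only if $\sum_ix_i=0$.
\end{lem}

\begin{proof}
The greedy procedure gives a solution by Lemma~\ref{LM:greedy}. Conversely, take any solution. The $p$ slots $\sigma_i(a_i)$ are distinct by (C1) and marked by (C2). By (C3), they are \emph{all} the marked slots. If $a<a_i$, then $\sigma_i(a)$ is marked, so it equals $\sigma_j(a_j)$ for some $j$, and (C1) forces $j<i$. Thus $a_i$ is the least element of $A$ whose slot is not used by a smaller index. By induction on $i$, the $a_i$ are the greedy ones, and they determine the $c_z$.

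Summing the first components of the marked slots gives $\sum_zc_z\cdot z=\sum_i(x_i+o(i,s_i))$. So the left side of (C4) equals $\sum_ix_i$.
\end{proof}

\subsection{Storing the Certificate}

Conditions (C3) and (C4) involve many unknowns, but these are short, and we can afford to add them up explicitly.

\begin{lem}\label{LM:adder}
Let $d$ be large. Let $f_1,\dots,f_P:\Sigma\to\Z_{\geq0}$ satisfy $\sum_t\max f_t\leq d^3$, and let $0\leq F\leq d^3$ be an integer. There is a list of $2$-letter constraints on $y_1,\dots,y_P\in\Sigma$ and $7P$ further letters, whose solutions project bijectively onto $\{y:\sum_tf_t(y_t)=F\}$.
\end{lem}

\begin{proof}
Write numbers with seven digits in base $M=\lfloor\sqrt{d/2}\rfloor$; note that $M^7>d^3$. Put $u_t=\sum_{t'\leq t}f_{t'}(y_{t'})$. The letter $(t,j)$ stores the $j$-th digit of $u_{t-1}$, the $j$-th digit of $f_t(y_t)$, and the carry into column $j$ in their addition. This needs $2M^2\leq d$ values, and the other values are forbidden. The letter determines the outgoing carry and the $j$-th digit of $u_t$.

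Check its three entries against the letters $(t-1,j)$, $y_t$ and $(t,j-1)$, respectively. The digits of $u_0$ and the carries into the first column are required to be $0$. By induction, these constraints force every letter to have its intended value. Finally, compare the digits of $u_P$ with those of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:hash}]
Each of the $2p$ unknowns $a_i,c_z$ has at most $8b^2$ values. So we may pack $h=\lfloor\log d/\log(8b^2)\rfloor$ of them into one letter, forbidding the unused values. This gives $P=\lceil2p/h\rceil$ letters $y_1,\dots,y_P$, which we call \emph{pages}. For large $d$ we have $P<d$ and $P=O(p\frac{\log b}b)$.

Condition (C3) has the form treated in Lemma~\ref{LM:adder}. For (C4), let $f_t(y_t)\in\{0,\dots,p-1\}$ represent the contribution of page $t$ to its left side. Introduce one more letter $y_0\in\{0,\dots,P\}$. Then (C4) holds if and only if
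\[
py_0+\sum_{t=1}^Pf_t(y_t)=pP
\]
for some $y_0$, and this $y_0$ is unique. Lemma~\ref{LM:adder} applies again. Altogether, the pages and the $2$-letter verification of (C3) and (C4) use $m=15P+8=O(p\frac{\log b}b)$ letters, all determined by the $a_i$ and $c_z$.

Condition (C1) consists of one constraint on $(x_i,a_i)$ and $(x_j,a_j)$ for each $i\leq j$. Condition (C2) consists of one constraint on $(x_i,a_i)$ and $c_z$ for each $i$ and $z$. We implement these in two ways.

Suppose that $q\in\{2,3\}$. Take $p=\lfloor d/(8b^2)^{12}\rfloor$ and use $A$ as the set of tags. Require the tag of the $i$-th main variable to equal the copy of $a_i$ in its page. Now (C1) and (C2) are $2$-letter constraints. By Lemma~\ref{LM:certify}, we have a $2$-query gadget of length $p$ and cost $m$. Theorem~\ref{TH:gadget} gives the rate
\[
\frac{1-12/p}{1+12m/p}\cdot\frac{\log p}{\log d}=1-O\Big(\frac{\log b}b\Big).
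\]

Suppose that $q\geq4$. Take $p=d$ and $g=\lfloor\frac{q-2}2\rfloor\geq\frac q5$. Divide $gp$ untagged main variables into $p$ groups of size $g$, and let $x_i$ stand for the sum of the $i$-th group. Read $a_i$ from its page. Each constraint then involves at most $2g+2\leq q$ variables, so we have a $q$-query gadget of length $gp$ and cost $m$. Theorem~\ref{TH:gadget} gives a rate of at least
\[
1-\frac{12(m+1)}{gp}=1-O\Big(\frac{\log b}{qb}\Big).\qedhere
\]
\end{proof}

\section{From Short Codes to LTCs}\label{sec:short}

We now turn to codes with prescribed distance. We first show that a short code defined by $q$-letter constraints yields a $q$-query LTC with almost the same parameters. We then supply two short codes.

\subsection{A General Construction}

Let $V$ be a finite $\F$-vector space and $D\subseteq V^L$ an $\F$-code. A \emph{tagging} of $D$ is a code $\widehat D\subseteq(V\times A)^L$, with $A$ a finite set, that projects bijectively onto $D$. Its rate is computed with respect to the alphabet $V\times A$. Taking $|A|=1$ shows that $D$ is a tagging of itself.

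\begin{thm}\label{TH:short}
For all $0<\veps<\delta<1$ there are arbitrarily large $L$ with the following property. Let $\F$ be any finite field, let $D\subseteq V^L$ be a nonzero $\F$-code of relative distance $\delta$, and let $\widehat D$ be a tagging of $D$ defined by $q$-letter constraints. Then there is a family of codes on a fixed alphabet with rate $(1-\veps)r(\widehat D)$, relative distance $\delta-\veps$, and a $q$-letter testing system. If $\widehat D=D$ and its constraints are linear, then so is the testing system.
\end{thm}

The code $B(\F)$ has two families of checks, and no letter of bounded size can contain all the checks on its symbols. We therefore divide the positions of $D$ into $s$ classes and give each class its own direction in an $s$-dimensional array. A letter of class $j$ performs the second family of checks in direction $j$, and the first family in all other directions. The missing checks follow from those of the other classes, because $D$ can recover an erased class.

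\begin{proof}
\emph{Parameters.} Choose an integer $s>1/\delta$, and then $K>12$ with $(1-12/K)^s\geq1-\veps$. Take $\Omega$, $\eta$, $\pi_\omega$, $T=T(\F)$ and $B=B(\F)$ from Theorem~\ref{TH:base}. Choose $\lambda>0$ with $|\Omega|\lambda^2<\eta\veps^2$. Let $L'$ be any multiple of the integer provided for $\lambda$ by Lemma~\ref{LM:expanders}, and put $L=sL'$. None of these choices depends on $\F$ or $D$.

Index the positions of $D$ by pairs $\ell=(j,k)\in[s]\times[L']$, and call $j$ the \emph{class} of $\ell$. Let $h=\dim D$. Choose linear functionals $\varphi_1,\dots,\varphi_h$ on $V^L$, each depending on a single position, that restrict to a basis of the dual of $D$. Let $j(t)$ be the class of the position of $\varphi_t$.

\emph{The code.} Let $G\in\calG$ and $n=|G|$, and take $g_1,\dots,g_{L'}\in G$ from Lemma~\ref{LM:expanders}. A word is an array of entries
\[
z(y,\vec\omega,\ell)\in V\qquad(y\in G,\ \vec\omega\in\Omega^s,\ \ell\in[s]\times[L']),
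\]
each accompanied by a tag in $A$. We call $y$ the \emph{hub} of the entry. The letters are indexed by $G$, and the entry $(y,\vec\omega,(j,k))$ is stored in the letter $g_k\pi_{\omega_j}(y)$. Each letter holds exactly one entry for each $(\vec\omega,\ell)$, so the alphabet is $(V\times A)^{|\Omega|^sL}$. We impose three kinds of constraints.
\begin{enumerate}[label=(E\arabic*)]
\item For all $y$ and $\vec\omega$, the word $z(y,\vec\omega,\cdot)$ with its tags satisfies the constraints of $\widehat D$.
\item For every $y$ and every $\ell$ of class $j$, the restriction of $z(y,\cdot,\ell)$ to each line of $\Omega^s$ in a direction other than $j$ lies in $T(V)$. (A line in direction $j'$ is obtained by fixing all coordinates except $\omega_{j'}$.)
\item For all $t\in[h]$ and $v\in G$, and every choice of the coordinates of $\vec\omega$ other than the $j(t)$-th, the word
\[
\omega_{j(t)}\longmapsto\varphi_t\big(z(\pi_{\omega_{j(t)}}^{-1}(v),\vec\omega,\cdot)\big)
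\]
lies in $T$.
\end{enumerate}
The constraints in (E1) involve at most $q$ letters. A constraint in (E2) concerns entries with the same $y$, $\omega_j$ and $\ell$, which lie in a single letter. A constraint in (E3) involves only the letter $g_kv$, where $(j(t),k)$ is the position of $\varphi_t$. Each hub is involved in $O(1)$ constraints, so there are $O(n)$ in all. If $\widehat D=D$ has linear constraints, all of them are linear.

\emph{The solutions.} By (E1), the tags at a hub are determined by the entries at that hub, so we may ignore them. Suppose that (E1) and (E2) hold at $y$. Take a block inside a line in direction $j$, and sum the words $z(y,\vec\omega,\cdot)$ over it. The result lies in $D$, and by (E2) it vanishes outside class $j$. Its weight is at most $L/s<\delta L$, so it is $0$. Thus the conclusion of (E2) holds in all $s$ directions. It follows that the solutions of (E1) and (E2) at $y$ form the space $D\otimes T^{\otimes s}$.

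The functionals $\varphi_t$ identify this space with $(T^{\otimes s})^h$. Expand the $t$-th component in a fixed basis of $T^{\otimes(s-1)}$, placed in the directions other than $j(t)$. The coefficients are $(\dim T)^{s-1}$ elements of $T$. Letting $y$ vary, we identify the solutions of (E1) and (E2), hub by hub, with tuples of $h(\dim T)^{s-1}$ words $x\in\F^{G\times\Omega}$ satisfying $x(y,\cdot)\in T$ for all $y$. We call these the \emph{base words}.

Since the basis vectors are linearly independent, (E3) holds at $v$ if and only if every base word $x$ has $(\omega\mapsto x(\pi_\omega^{-1}(v),\omega))\in T$. By \eqref{EQ:blocks}, the codewords therefore correspond exactly to the tuples of base words lying in $B$.

\emph{Rate.} The $\F$-dimension of the space of these tuples is
\[
h(\dim T)^{s-1}\dim B\geq(1-12/K)^s\,h\,|\Omega|^sn .
\]
A word has $|\Omega|^sLn$ entries in $V\times A$, so the rate is at least $(1-\veps)r(\widehat D)$.

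\emph{Testability.} Suppose that a word violates $\nu$ constraints. At each hub where (E1) or (E2) fails, replace all entries by $0$, with the appropriate tags. This changes $O(\nu)$ letters, and afterwards $O(\nu)$ constraints of type (E3) fail. Each base word thus has $O(\nu)$ nonzero block sums. By Theorem~\ref{TH:base}(ii), we can move all the base words into $B$ by changing them at $O(\nu)$ hubs. This changes $O(\nu)$ further letters and produces a codeword.

\emph{Distance.} Let $z\neq0$ be the difference of two codewords with the tags removed. One of its base words is nonzero, so by Theorem~\ref{TH:base}(i), $z$ is nonzero at $\eta n$ or more hubs. Let $Y\subseteq G$ be the set of letters where $z$ is nonzero, and suppose that $|Y|<(\delta-\veps)n$. Call $v\in G$ \emph{dense} if $g_kv\in Y$ for at least $\delta L'$ values of $k$. Lemma~\ref{LM:expanders} gives
\[
\sum_{v\in G}\Big(\frac{\#\{k:g_kv\in Y\}}{L'}-\frac{|Y|}n\Big)^2\leq\lambda^2n,
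\]
so at most $\lambda^2n/\veps^2$ elements are dense.

If $z$ is nonzero at $y$, then some $z(y,\vec\omega,\cdot)$ is a nonzero word of $D$. This word has at least $\delta L'$ nonzero positions in some class $j$, so $\pi_{\omega_j}(y)$ is dense. Hence $z$ is nonzero at no more than $|\Omega|\lambda^2n/\veps^2<\eta n$ hubs, a contradiction.
\end{proof}

\subsection{A Linear Short Code}

Put $\psi(\delta)=1-(1-\delta)^q$. For $q\geq2$ and $0<\delta<1$, we have $\delta<\psi(\delta)\leq q\delta$.

\begin{lem}\label{LM:generic}
Fix $\F$, $q\geq2$ and $0<\delta<1$. For every $L$ there is an $\F$-code $D\subseteq V^L$, for some $V$, which is defined by linear $q$-letter constraints, has relative distance $\delta$, and has rate $1-\frac{\delta}{\psi(\delta)}-o(1)$ as $L\to\infty$.
\end{lem}

\begin{proof}
Let $e=\lfloor L^{q-1}\psi(\delta)/\delta\rfloor$. Put $e$ scalar unknowns at each of the $L$ positions. For each tuple in $[L]^q$, write one homogeneous linear equation in the unknowns at the positions of that tuple, using independent indeterminates as coefficients.

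A set of $s\leq\delta L$ positions meets $L^q\psi(s/L)$ tuples. Since $\psi$ is concave and $\psi(0)=0$, this number is at least $L^q\cdot\frac sL\cdot\frac{\psi(\delta)}\delta\geq es$. By Hall's theorem, the unknowns at any set of at most $\delta L$ positions can be matched to distinct equations involving them. The corresponding columns of the coefficient matrix thus have a maximal minor that is a nonzero polynomial over $\F$.

Over a large enough finite extension $\F'$ of $\F$, we can choose the coefficients so that none of these finitely many minors vanishes. Take $V=(\F')^e$, and let $D$ be the solution space. It has no nonzero word of weight at most $\delta L$, and its rate is at least $1-\frac{L^q}{eL}$.
\end{proof}

\subsection{A Non-Linear Short Code}

\begin{lem}\label{LM:squares}
For all $L$, $0<\delta<1$ and $\veps>0$, there are a prime $p$ and a nonzero $\F_p$-code $D\subseteq V^L$ of relative distance $\delta$, admitting a tagging of rate $(1-\veps)(1-\delta)$ that is defined by $2$-letter constraints.
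\end{lem}

\begin{proof}
Let $p>L$ be prime, $V=\F_p^e$ and $\rho=\lfloor\delta L\rfloor$. Let $D$ be the interleaved Reed--Solomon code
\[
D=\Big\{z\in V^L:\sum_{\ell=1}^L\ell^kz_\ell=0\text{ for }0\leq k<\rho\Big\}.
\]
It has minimum distance $\rho+1$ and rate $1-\rho/L\geq1-\delta$. Represent elements of $V$ by vectors in $\{0,\dots,p-1\}^e\subseteq\Z^e$. Then $z\in D$ if and only if there are vectors $c_k\in\{0,\dots,L^L\}^e$ with
\begin{equation}\label{EQ:carry}
\sum_\ell\ell^kz_\ell=pc_k\qquad(0\leq k<\rho),
\end{equation}
and these vectors are unique.

A tag consists of such vectors $c_k$ together with integers $\gamma_{\ell\ell'}$ and $\theta_{\ell k}$ between $0$ and $ep^2L^L$. We require all $L$ tags to be equal. We also require that
\[
\gamma_{\ell\ell'}=\langle z_\ell,z_{\ell'}\rangle,\qquad\theta_{\ell k}=\langle z_\ell,c_k\rangle,
\]
where $\gamma_{\ell\ell'}$, $\theta_{\ell k}$ and $c_k$ are read from the tag at position $\ell$. Finally, we require the tag to satisfy
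\[
\sum_{\ell,\ell'}(\ell\ell')^k\gamma_{\ell\ell'}-2p\sum_\ell\ell^k\theta_{\ell k}+p^2\|c_k\|^2=0\qquad(0\leq k<\rho).
\]
All of these are $2$-letter constraints. Given the earlier ones, the last says that $\|\sum_\ell\ell^kz_\ell-pc_k\|^2=0$, which is \eqref{EQ:carry}. So they define a tagging of $D$. The set $A$ of tags satisfies
\[
\frac{\log|A|}{\log|V|}\leq\frac{L\log(L^L+1)}{\log p}+\frac{2L^2\log(ep^2L^L+1)}{e\log p}.
\]
This is at most $\veps$ if we choose first $p$ and then $e$ large enough.
\end{proof}

\section{The Best Rate of Good LTCs}\label{sec:final}

It remains to record the upper bounds and to combine the preceding results. The upper bounds use only that the codes are defined by $q$-letter constraints.

\begin{prp}\label{PR:upper}
Let $q,d\geq2$, $k\geq1$ and $0<\delta<1$. Then:
\begin{enumerate}[label=(\roman*)]
\item $R(q,d)\leq1-\frac1{2q\ln d}$;
\item $R_\F(q,k,\delta)\leq1-\frac\delta{\psi(\delta)}\leq1-\frac1q$.
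\end{enumerate}
\end{prp}

\begin{proof}
(i) Let $C\subseteq\Sigma^n$ be defined by $q$-letter constraints and have minimum distance at least $2$. Given an ordering of $[n]$ and $x\in C$, let $N_i$ be the number of values taken at position $i$ by the codewords that agree with $x$ at all earlier positions. For a uniformly random $x\in C$, the chain rule for entropy gives $\ln|C|\leq\sum_i\mathbb E\ln N_i$.

Now choose the ordering uniformly as well. Fix $x$, $i$ and $a\neq x_i$. Changing $x_i$ to $a$ violates some constraint, which involves $i$ and at most $q-1$ other positions. With probability at least $\frac1q$, all of these precede $i$, and then $a$ is not counted in $N_i$. Hence $\mathbb EN_i\leq d-\frac{d-1}q\leq d(1-\frac1{2q})$. Jensen's inequality gives $\ln|C|\leq n(\ln d-\frac1{2q})$.

(ii) Let $C\subseteq(\F^k)^n$ have relative distance $\delta$ and be defined by linear $q$-letter constraints. Split these into scalar equations, and keep a maximal independent subset. It has $m=(1-r(C))kn$ members. Let $S$ be a uniformly random set of $s=\lceil\delta n\rceil-1$ positions. No nonzero codeword is supported on $S$, so at least $ks$ of the equations involve a position in $S$. Each does so with probability at most $1-\binom{n-q}s/\binom ns=\psi(\delta)+o(1)$. Therefore $(1-r(C))\psi(\delta)\geq\delta-o(1)$ as $n\to\infty$.
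\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:rate}]
The upper bounds follow from Proposition~\ref{PR:upper}, since $\ln d\leq\log d$. Proposition~\ref{PR:simple} gives the lower bounds in (ii) and the bound $\frac1{60}$ in (i), because $\frac{q-2}{q+10}\geq\frac1{13}$ for $q\geq3$.

For $d\geq d_0$, the remaining bound is Theorem~\ref{TH:hash}. Increase $c$ so that $c\log\log4d\geq12\log d$ for all $2\leq d<d_0$. For these $d$, it suffices to show that $R(q,d)\geq1-\frac{12}q$. This is trivial for $q=2$, and follows from Proposition~\ref{PR:simple}(i) for $q\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:tradeoff}]
The upper bounds are the Singleton bound and Proposition~\ref{PR:upper}(ii). For the lower bounds, let $\veps>0$ be small and put $\delta'=\delta+\veps$. Take a large $L$ provided by Theorem~\ref{TH:short} for $\delta'$ and $\veps$.

Apply that theorem to the tagging given by Lemma~\ref{LM:squares} for $\delta'$. We obtain codes of relative distance $\delta$ and rate $(1-\veps)^2(1-\delta')$ with a $2$-letter testing system. Applying it instead to the code of Lemma~\ref{LM:generic}, we obtain $\F$-codes of relative distance $\delta$ and rate $(1-\veps)\big(1-\frac{\delta'}{\psi(\delta')}-\veps\big)$ with a linear $q$-letter testing system. Now apply Lemma~\ref{LM:enlarge} and let $\veps\to0$.
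\end{proof}

\end{document}
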